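\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\E}{\mathcal E}
\newcommand{\B}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\def\le{\leqslant}
\def\ge{\geqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Solitons in conformal sigma models]
{Existence of solitons in every homotopy class for conformal sigma models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study two conformally invariant energies for maps from a sphere. For the $3$-energy of maps $\Sp^3\to\Sp^2$, known in physics as the Nicole model, we prove that a minimizer exists for every value of the Hopf invariant. For the $H^{n/2}$-energy, $n\ge3$, we prove that every element of $\pi_n(\Sp^k)$ contains a smooth minimizer, and likewise for a class of homogeneous targets. When the energy is local, the Dirichlet problem with non-constant data also has a minimizer in every homotopy class. The reason is that any two solitons attract each other, once they are suitably oriented and placed at very different scales.
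\end{abstract}

\maketitle

\section{Introduction}\label{intro}

\emph{Topological solitons} are fields of finite energy which cannot be deformed into the vacuum. Prominent examples in three dimensions are the knotted \emph{Hopf solitons} \cite{FN}. These are maps $u:\R^3\to\Sp^2$, classified by their Hopf invariant $Q\in\pi_3(\Sp^2)=\Z$. By Derrick's scaling argument \cite{De}, the Dirichlet energy supports no solitons in dimension $n\ge3$. One remedy is to replace it by a \emph{conformally invariant} energy, and the basic question is then which homotopy classes contain a field of least energy. In this paper we answer this question for two such models.

Throughout, $\R^n\cup\{\infty\}$ is identified with $\Sp^n$ by stereographic projection, and fields take values in a closed manifold $N\subset\R^d$. The first model, introduced by Nicole \cite{Ni}, is
\begin{equation}\label{I}\tag{I}
E(u)=\int_{\R^3}|\nabla u|^3\,dx,\qquad n=3,\quad N=\Sp^2.
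\end{equation}
Its critical points are the \emph{$3$-harmonic maps} $\Sp^3\to\Sp^2$, i.e. the solutions of
\begin{equation}\label{eq:EL1}
-\operatorname{div}(|\nabla u|\nabla u)=|\nabla u|^3u.
\end{equation}
The second model is
\begin{equation}\label{II}\tag{II}
E(u)=\int_{\R^n}|(-\Delta)^{n/4}u|^2\,dx,\qquad n\ge3.
\end{equation}
Here we assume that $N$ is a simply connected orbit of a compact connected group $G\subset SO(d)$, and that the stabilizer $G_p$ of a point $p\in N$ acts irreducibly on $T_pN$. This covers the spheres $\Sp^k$ with $k\ge2$, the complex projective spaces and Grassmannians, and the groups $SU(k)$. The critical points are the \emph{$n/2$-harmonic maps} \cite{DL,Sc}, which solve
\begin{equation}\label{eq:EL2}
(-\Delta)^{n/2}u\perp T_uN.
\end{equation}
For even $n$ they are the extrinsic polyharmonic maps, and for $n=4$ the biharmonic maps.

Let $X=W^{1,3}(\Sp^3;\Sp^2)$ in case \eqref{I} and $X=H^{n/2}(\Sp^n;N)$ in case \eqref{II}. Every $u\in X$ has a homotopy class $[u]\in\pi_n(N)$, see \cite{BN} and Section \ref{sec:cond}. We shall study
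\begin{equation}\label{eq:inf}
m(\alpha):=\inf\{E(u):\ u\in X,\ [u]=\alpha\},\qquad\alpha\in\pi_n(N).
\end{equation}
The direct method does not apply, since a minimizing sequence may break into several pieces living at different scales. This really happens: for the $3$-energy of maps $\Sp^3\to\Sp^3$ the infimum is attained only in the degrees $0,\pm1$, cf. \cite{Ri}. The general theory, which goes back to Sacks and Uhlenbeck \cite{SU}, describes the splitting and provides minimizers in a \emph{generating set} of classes, see \cite{DK} for the $n$-energy, \cite{GN} for energies of higher order and \cite{MS} for fractional energies.

For \eqref{I}, Rivi\`ere \cite{Ri} proved that $m(Q)$ grows like $|Q|^{3/4}$ and deduced that minimizers exist for \emph{infinitely many} $Q$. His argument does not tell which ones. The minimality of the Hopf map itself is studied in \cite{Ri} and, through a sharp curl--Sobolev inequality, in the recent work \cite{WZ}. Solitons of higher charge were computed numerically in \cite{GiS}. For \eqref{II} with $n=4$ and $N=\Sp^4$, Angelsberg \cite{An} obtained a topologically non-trivial solution. To our knowledge, existence in all classes has remained open for both models.

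\begin{theorem}\label{thm:main}
Let $E$ be given by \eqref{I} or \eqref{II}. Then $m(\alpha)$ is attained for every $\alpha\in\pi_n(N)$. In addition:
\begin{enumerate}
\item Every minimizer belongs to $C^{1,\gamma}(\Sp^3)$ for some $\gamma>0$ in case \eqref{I}, and to $C^\infty(\Sp^n)$ in case \eqref{II}.
\item For all $\alpha,\beta\ne0$ the strict binding inequality holds:
\begin{equation}\label{eq:bind}
m(\alpha+\beta)<m(\alpha)+m(\beta).
\end{equation}
\item If $\alpha\neq0$, every minimizing sequence has a subsequence which converges strongly in $X$ to a minimizer, after translations and dilations of $\R^n$.
\end{enumerate}
\end{theorem}

Thus the Nicole model has a ground state of \emph{every} Hopf charge, and \emph{every} element of $\pi_n(\Sp^k)$, $n\ge3$, is represented by a smooth minimizing $n/2$-harmonic map. The same mechanism works in the presence of a boundary.

\begin{theorem}\label{thm:dir}
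Let $E$ be given by \eqref{I}, or by \eqref{II} with $n$ even. Let $\Omega\subset\R^n$ be a smooth, bounded, connected open set and let $u_0\in X$ have non-constant trace on $\partial\Omega$. Then, for every $\alpha\in\pi_n(N)$,
\[
m_\Omega(\alpha):=\inf\{E(u):\ u\in X,\ u=u_0\text{ outside }\Omega,\ [u]=\alpha\}
\]
is attained by a map which solves \eqref{eq:EL1}, respectively \eqref{eq:EL2}, in $\Omega$.
\end{theorem}

In particular, these Dirichlet problems have infinitely many solutions whenever $\pi_n(N)$ is infinite. For biharmonic maps into $\Sp^4$, minimizers in two classes were found in \cite{An} for special boundary data. For harmonic maps from a disc into $\Sp^2$, Brezis and Coron \cite{BC} and Jost \cite{Jo} found minimizers in two classes, and there the number two cannot be improved in general \cite{BC}.

Our proof follows the scheme by which Antonelli and Sparber \cite{AS}, building on \cite{We}, constructed solitary waves in dipolar gases. One minimizes a scale invariant functional, recovers non-trivial weak limits by means of its symmetries as in \cite{Li}, splits the functional with the lemma of Brezis and Lieb \cite{BL}, and excludes the splitting by a strict inequality. In \cite{AS} this inequality is algebraic and comes from homogeneity. Under a topological constraint it has to come from an actual attraction between the pieces. Conformal invariance lets us move any point of a soliton to infinity, so we can always arrange that its far field is a non-zero \emph{dipole}. In case \eqref{II} the resulting interaction changes sign with the orientation, just as the kernel in \cite{AS} does, and can therefore be made attractive. In case \eqref{I} the interaction is nonlinear already at leading order, and we estimate it by an explicit construction.

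\begin{remark}
Inserting a small bubble at a point where the differential does not vanish is the idea of \cite{BC,Jo}. A related gluing of two minimizers, one of them inverted, was used for Willmore surfaces in \cite{BK}, and the choice of an attractive orientation for two multipoles appears in \cite{MSS}. The splitting result of Section \ref{sec:var} is of a known type \cite{DK,Ri,GN}, and our proof of it uses a covering argument in hyperbolic space due to Van Schaftingen \cite{VS}. The new ingredient is Proposition \ref{prop:bind}.
\end{remark}

\begin{remark}
We obtain no information on the uniqueness, the symmetry or the knot type of the minimizers. Nor do we treat the $n$-energy for $n\ge4$: the proof in case \eqref{I} depends on the dimensions of both the domain and the target.
\end{remark}

In Section \ref{sec:cond} we define the class $[u]$ and show that a non-trivial class requires a definite amount of energy. Section \ref{sec:var} deals with the regularity of minimizers and the splitting of minimizing sequences. The attraction between two solitons is established in Section \ref{sec:bind}, and both theorems are proved in Section \ref{sec:proof}.

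\section{Necessary conditions for non-trivial topology}\label{sec:cond}

Let $Y$ denote $W^{1,3}(\Sp^3;\R^3)$, respectively $H^{n/2}(\Sp^n;\R^d)$. In both cases
\[
E(f)=\|Df\|_{L^q(\R^n)}^q,\qquad (D,q)=(\nabla,3)\quad\text{or}\quad(D,q)=((-\Delta)^{n/4},2).
\]
Recall that $E$ is invariant under all M\"obius transformations, and that $E^{1/q}$ is equivalent to the usual norm on $Y$ modulo constants (see \cite{Be} for case \eqref{II}). We write
\[
\tilde f(x):=f(x/|x|^2),
\]
so that $E(\tilde f)=E(f)$. We fix $\delta>0$ and $\Pi\in C_c^\infty(\R^d;\R^d)$ such that $\Pi$ is the nearest point projection onto $N$ on the $3\delta$-neighbourhood of $N$. For $p\in N$, the derivative $\Pi'(p)$ is the orthogonal projection onto $T_pN$.

Let $\Hy=\R^n\times(0,\infty)$, with the hyperbolic metric $t^{-2}(dx^2+dt^2)$. We fix a radial function $0\le\varphi\in C_c^\infty(B_1)$ of integral one, and associate to $u\in X$ its extension
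\[
U(x,t):=\int_{\R^n}\varphi(y)\,u(x+ty)\,dy
\]
and the closed set
\[
Z(u):=\{\xi\in\Hy:\ \dist(U(\xi),N)\ge\delta\}.
\]
Extensions will always be denoted by the corresponding capital letter. For $\xi=(x,t)$ we put $g_\xi(y)=x+ty$. The extension of $u\circ g_\xi$ is then the composition of $U$ with the hyperbolic isometry $(y,s)\mapsto(x+ty,ts)$, which sends $o:=(0,1)$ to $\xi$.

\begin{lemma}\label{lem:cover}
For $u\in X$, the set $Z(u)$ is covered by at most $CE(u)^{2n/q}$ hyperbolic balls of radius one, where $C$ does not depend on $u$. In particular, $Z(u)$ is compact.
\end{lemma}

\begin{proof}
Since $u$ takes values in $N$, Jensen's inequality gives
\[
\dist(U(x,t),N)^{2n}\le\frac{C}{t^{2n}}\int_{B_t(x)}\int_{B_t(x)}|u(y)-u(z)|^{2n}\,dy\,dz.
\]
We integrate with respect to the hyperbolic volume. For given $y,z$, only $t>|y-z|/2$ and $x\in B_t(y)$ contribute, whence
\begin{equation}\label{eq:vol}
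\int_\Hy\dist(U,N)^{2n}\,\frac{dx\,dt}{t^{n+1}}\le C\iint\frac{|u(y)-u(z)|^{2n}}{|y-z|^{2n}}\,dy\,dz\le CE(u)^{2n/q}.
\end{equation}
The last step uses the conformal invariance of the double integral and the Sobolev embeddings $H^{n/2}\subset W^{1,n}\subset W^{1/2,2n}$ on $\Sp^n$.

As $N$ is bounded, we have $t|\nabla U|\le C$, i.e. $U$ is uniformly Lipschitz on $\Hy$. Hence $\dist(U,N)\ge\delta/2$ on a ball of fixed radius $r_0\le1/2$ around each point of $Z(u)$. By \eqref{eq:vol}, a $1$-separated subset of $Z(u)$ has at most $CE(u)^{2n/q}$ elements. A maximal one yields the covering.
\end{proof}

Since $N$ is simply connected, a continuous map from an oriented $n$-sphere into $N$ determines an element of $\pi_n(N)$. We orient all spheres in $\Hy$ like the sphere at infinity $\partial\Hy=\Sp^n$. We shall repeatedly use the following standard \emph{addition rule}: if a continuous $N$-valued map is defined on a ball with finitely many disjoint balls removed from its interior, then its class on the outer sphere is the sum of its classes on the inner spheres.

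For $u\in X$ we now define $[u]$ as the class of $\Pi\circ U|_{\partial\B}$, where $\B\subset\Hy$ is any open hyperbolic ball containing $Z(u)$. By the addition rule this does not depend on $\B$. It is unchanged by translations, rotations and dilations of $\R^n$. If $u$ is continuous on $\Sp^n$, then $U$ extends continuously to $\Hy\cup\Sp^n$ with boundary values $u$, so $[u]$ is the usual homotopy class.

\begin{lemma}\label{lem:class}
Let $u,v\in X$.
\begin{enumerate}
\item There is $\eps_0>0$, independent of $u$, such that $[u]\ne0$ implies $E(u)\ge\eps_0$.
\item If $\|u-v\|_{L^\infty}<\delta$, then $[u]=[v]$.
\item Let $u$ be continuous at $0$ and $v$ be continuous at $\infty$, with $u(0)=v(\infty)=p$. If $w_\lambda\in X$ satisfies
\begin{equation}\label{eq:close}
\|w_\lambda-u-v(\cdot/\lambda)+p\|_{L^\infty}\to0\quad\text{as }\lambda\to0,
\end{equation}
then $[w_\lambda]=[u]+[v]$ for small $\lambda$.
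\end{enumerate}
\end{lemma}

\begin{proof}
If $E(u)$ is small, then $Z(u)=\emptyset$ by Lemma \ref{lem:cover}, and hence $[u]=0$. This proves (1). For the other two assertions, let $\B$ be a ball containing $Z(u)\cup Z(v)$. In the situation of (2), the maps $\Pi(U+s(V-U))$, $0\le s\le1$, form an $N$-valued homotopy on $\partial\B$.

To prove (3), let $|\xi|$ denote the Euclidean norm. We have $U(\xi)\to p$ as $|\xi|\to0$ and $V(\xi)\to p$ as $|\xi|\to\infty$. Thus \eqref{eq:close} implies, uniformly in $\xi$,
\[
W_\lambda(\xi)=\begin{cases}U(\xi)+o(1),&|\xi|\ge\sqrt\lambda,\\ V(\xi/\lambda)+o(1),&|\xi|\le\sqrt\lambda.\end{cases}
\]
For small $\lambda$, the ball $\B$ lies in the first region and $\lambda\B$ in the second. Outside these two balls $\dist(W_\lambda,N)<2\delta$, and on their boundaries $\Pi\circ W_\lambda$ has the classes $[u]$ and $[v]$. The addition rule concludes the proof.
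\end{proof}

\section{The variational problem}\label{sec:var}

We first discuss the regularity of minimizers. In case \eqref{II} we write $P=(-\Delta)^{n/2}$ and denote by $\E$ the symmetric bilinear form with $\E(f,f)=E(f)$. We shall use the following known results.
\begin{enumerate}
\item[(R1)] A weak $W^{1,3}$-solution of \eqref{eq:EL1} on an open subset of $\R^3$, with values in $\Sp^2$, is locally of class $C^{1,\gamma}$, see \cite{Fu,St,MY} and \cite{HL}.
\item[(R2)] For even $n$, a weak $H^{n/2}$-solution of \eqref{eq:EL2} on an open subset of $\R^n$, with values in a closed manifold, is smooth \cite{GS}.
\item[(R3)] For odd $n$, a weak $\dot H^{n/2}$-solution of \eqref{eq:EL2} on $\R^n$, with values in a closed manifold, is locally H\"older continuous \cite{DL} (see also \cite{Sc}).
\end{enumerate}
By a \emph{regular solution} we mean a locally $C^{1,\gamma}$ solution of \eqref{eq:EL1} in case \eqref{I}, and a smooth solution of \eqref{eq:EL2} in case \eqref{II}.

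\begin{lemma}\label{lem:reg}
A minimizer for $m(\alpha)$ is a regular solution on all of $\Sp^n$. In the setting of Theorem \ref{thm:dir}, a minimizer for $m_\Omega(\alpha)$ is a regular solution in $\Omega$.
\end{lemma}

\begin{proof}
Recall that $Y\cap L^\infty$ is stable under composition with smooth functions, and that
\begin{equation}\label{eq:alg}
E(fg)^{1/q}\le C\big(\|f\|_{L^\infty}E(g)^{1/q}+\|g\|_{L^\infty}E(f)^{1/q}\big).
\end{equation}
Let $u$ be a minimizer and let $\phi\in Y\cap L^\infty$, with compact support in $\Omega$ in the case of $m_\Omega$. By Lemma \ref{lem:class}(2), the map $\Pi(u+s\phi)$ is admissible for small $|s|$. Differentiating at $s=0$, we obtain the weak form of \eqref{eq:EL1}, respectively
\begin{equation}\label{eq:weak}
\E(u,\Pi'(u)\phi)=0,
\end{equation}
which is the weak form of \eqref{eq:EL2}. In the case of $m(\alpha)$, the map $\tilde u$ solves the same equation, so the point $\infty$ plays no special role. In view of (R1) and (R2), it remains to consider $m(\alpha)$ in case \eqref{II} with $n$ odd. Then $u\in C^{0,\gamma}(\Sp^n)$ for some $\gamma\in(0,1)$ by (R3), and we have to deduce smoothness.

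Let $u_h=u(\cdot+h)$ and $\phi=u_h-u$. Taylor's formula gives
\[
\phi=\Pi(u_h)-\Pi(u)=\Pi'(u)\phi+\Gamma(u,u_h)[\phi,\phi],
\]
with a smooth family $\Gamma$ of bilinear maps. There is a similar formula with $u$ and $u_h$ exchanged. Using \eqref{eq:weak} for $u$ and for $u_h$, and then \eqref{eq:alg}, we find
\begin{align*}
E(\phi)&=-\E\big(u_h,\Gamma(u_h,u)[\phi,\phi]\big)-\E\big(u,\Gamma(u,u_h)[\phi,\phi]\big)\\
&\le C\big(\|\phi\|_{L^\infty}E(\phi)^{1/2}+\|\phi\|_{L^\infty}^2\big).
\end{align*}
Hence $\|Du(\cdot+h)-Du\|_{L^2}\le C|h|^\gamma$, so that $u\in H^{n/2+2\sigma}_{\rm loc}$ with $\sigma=\gamma/4$.

Now assume that $u\in H^s_{\rm loc}$ for some $s\ge n/2+2\sigma$. Given a ball $O$, let $f=\chi u$, where $\chi\in C_c^\infty$ equals one near $\overline O$. Put $K=\Pi'(f)$, which is the sum of a constant and an $H^s$-function, and let $T_K$ be the paraproduct with $K$. The paralinearization, commutator and product estimates of \cite{Bo} (see also \cite[Chapter 2]{BCD}) yield
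\[
\Pi(f)-T_Kf\in H^{s+\sigma}_{\rm loc},\qquad[P,T_K]f,\ \ KPf-T_KPf\in H^{s-n+\sigma}_{\rm loc}.
\]
In $O$ we have $f=\Pi(f)$ and $KPu=0$, and $Pu-Pf$ is smooth there. Since $P$ is pseudolocal, we obtain, modulo $H^{s-n+\sigma}_{\rm loc}(O)$,
\[
Pf\equiv PT_Kf\equiv T_KPf\equiv KPf\equiv0.
\]
By ellipticity $u\in H^{s+\sigma}_{\rm loc}$, and iteration shows that $u$ is smooth.
\end{proof}

Next, we describe how a sequence of bounded energy may split.

\begin{proposition}\label{prop:split}
Let $u_j\in X$ satisfy $[u_j]=\alpha$ and $E(u_j)\to e<\infty$. Along a subsequence there are $l\ge0$, points $\xi^0_j=o,\xi_j^1,\dots,\xi_j^l\in\Hy$ and maps $v^0,\dots,v^l\in X$ such that $u_j\circ g_{\xi_j^i}\to v^i$ weakly in $Y$ and almost everywhere, and
\begin{equation}\label{eq:split}
\sum_{i=0}^l[v^i]=\alpha,\qquad\sum_{i=0}^lE(v^i)\le e.
\end{equation}
\end{proposition}

\begin{proof}
Consider the point $o$ together with the centres of the balls which cover $Z(u_j)$ according to Lemma \ref{lem:cover}. Along a subsequence their number is constant, and each mutual distance either stays bounded or tends to infinity. We keep one point from each group of points at bounded distance, choosing $o$ in its own group. This gives points $\xi^i_j$ and a radius $R$ with
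\[
Z(u_j)\subset\bigcup_{i=0}^l\B_R(\xi_j^i),\qquad\dist_\Hy(\xi^i_j,\xi^k_j)\to\infty\quad(i\ne k).
\]
By the invariance of $E$, the maps $u_j\circ g_{\xi^i_j}$ are bounded in $Y$. We may thus assume that they converge weakly and almost everywhere to some $v^i\in X$. Their extensions then converge to $V^i$ locally uniformly in $\Hy$.

Enlarge $R$ so that $Z(v^i)\subset\B_R(o)$ for all $i$. For large $j$ the balls $\B_R(\xi^i_j)$ have disjoint closures, and $\Pi\circ U_j$ has the class $[v^i]$ on the boundary of the $i$-th ball. Outside the balls, $\Pi\circ U_j$ is continuous with values in $N$. The addition rule gives the first part of \eqref{eq:split}.

For the second part, let $q'$ be the exponent dual to $q$ and write $\xi^i_j=(x^i_j,t^i_j)$. Given vector-valued $\psi^0,\dots,\psi^l\in C_c(\R^n)$, set
\[
\psi^i_j:=(t^i_j)^{-n/q'}\,\psi^i\circ g_{\xi_j^i}^{-1}.
\]
This rescaling is an isometry of $L^{q'}$, and
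\[
\int_{\R^n} Du_j\cdot\psi^i_j\,dx=\int_{\R^n} D(u_j\circ g_{\xi_j^i})\cdot\psi^i\,dx\to\int_{\R^n} Dv^i\cdot\psi^i\,dx.
\]
If we undo the $i$-th rescaling, the function $\psi^k_j$ with $k\ne i$ becomes $t_j^{n/q'}\psi^k(x_j+t_j\,\cdot)$, where $|x_j|+|\log t_j|\to\infty$. Along a subsequence this tends to zero almost everywhere. Repeated use of the Brezis--Lieb lemma \cite{BL} therefore shows that $\|\sum_i\psi^i_j\|_{L^{q'}}^{q'}\to\sum_i\|\psi^i\|_{L^{q'}}^{q'}$. By H\"older's inequality,
\[
\sum_i\int_{\R^n} Dv^i\cdot\psi^i\,dx\le e^{1/q}\Big(\sum_i\|\psi^i\|_{L^{q'}}^{q'}\Big)^{1/q'}.
\]
Letting $\psi^i\to|Dv^i|^{q-2}Dv^i$ in $L^{q'}$ completes the proof.
\end{proof}

\section{The interaction of two solitons}\label{sec:bind}

The splitting will be ruled out by the following result.

\begin{proposition}\label{prop:bind}
Let $u\in X$ be a regular, non-constant solution in a connected open set $\Omega\subset\R^n$, and let $v$ be a regular, non-constant solution on $\Sp^n$. Then there is $w\in X$, equal to $u$ outside $\Omega$, such that
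\[
[w]=[u]+[v],\qquad E(w)<E(u)+E(v).
\]
\end{proposition}

We start with a normalization common to both models; in case \eqref{I} we put $G=SO(3)$. After a translation we may assume that $0\in\Omega$ and $\nabla u(0)\ne0$. We may also compose $\tilde v$ with translations, rotations and dilations of $\R^n$, and with elements of $G$. All these groups are connected, so this changes neither $[v]$ nor $E(v)$, and $v$ remains a regular solution. Hence we can assume
\begin{equation}\label{eq:norm}
u(0)=\tilde v(0)=p,\qquad A:=\nabla u(0)\ne0,\qquad B:=\nabla\tilde v(0)\ne0,
\end{equation}
where $A,B:\R^n\to T_pN$. The rescaled map
\[
v_\lambda(x):=v(x/\lambda)=\tilde v(\lambda x/|x|^2)
\]
then has the dipole tail $p+\lambda Bx/|x|^2$. We are still free to replace $B$ by $hBR$, with $h\in G_p$ and $R\in SO(n)$.

\begin{proof}[Proof of Proposition \ref{prop:bind} in case \eqref{II}]
We first choose the orientation. By irreducibility, the ranges of the maps $hB$, $h\in G_p$, span $T_pN$. Thus $A^ThB\ne0$ for some $h$. If $s_1\ge\dots\ge s_n\ge0$ are the singular values of this $n\times n$ matrix, there is $R\in SO(n)$ with
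\[
\tr(A^ThBR)\ge s_1+\dots+s_{n-1}-s_n\ge s_1>0,
\]
where we have used $n\ge3$. We may therefore assume that
\begin{equation}\label{eq:orient}
\tr(A^TB)>0.
\end{equation}

Next, recall that $Pf=2^n(1+|x|^2)^{-n}\mathcal Pf$, where $\mathcal P$ is the operator on $\Sp^n$ which multiplies spherical harmonics of degree $\ell$ by $\ell(\ell+1)\cdots(\ell+n-1)$, cf. \cite{Be}. For $f\in C^\infty(\Sp^n)$ we thus have $|Pf|\le C(1+|x|)^{-2n}$ and $\E(f,g)=\int Pf\cdot g\,dx$ for all $g\in Y$. The measure $Pf\,dx$ has total mass zero and transforms by pull-back under M\"obius maps. Moreover, $P$ has the fundamental solution $-\gamma_n^{-1}\log|x|$ with $\gamma_n>0$, and $f+\gamma_n^{-1}\log|\cdot|*Pf$ is constant. Differentiating this at the origin for $f=\tilde v$, we obtain
\begin{equation}\label{eq:dipole}
\int_{\R^n}Pv(x)\cdot Ax\,dx=\int_{\R^n}P\tilde v(y)\cdot\frac{Ay}{|y|^2}\,dy=\gamma_n\tr(A^TB).
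\end{equation}

Fix $\chi\in C_c^\infty(\Omega)$ with $0\le\chi\le1$ and $\chi=1$ on a ball $O$ around the origin. For small $\lambda>0$ put $a=u-p$, $b=v_\lambda-p$ and
\[
w:=\Pi(u+\chi b),\qquad r:=w-u-b.
\]
Since $u$ is smooth in $\Omega$ and $v$ is smooth on $\Sp^n$, we have for every $k\ge0$
\begin{equation}\label{eq:ab}
|x|^k|\nabla^ka|\le C_k|x|\ \text{ on }\operatorname{supp}\chi,\qquad|x|^k|\nabla^kb|\le C_k\min\Big(1,\frac\lambda{|x|}\Big)\ \text{ on }\R^n.
\end{equation}
The point $u+\chi b$ is within $C\sqrt\lambda$ of $u$ if $|x|\ge\sqrt\lambda$, and within $C\sqrt\lambda$ of $v_\lambda$ otherwise. Hence $w\in X$ and $w-u\in C_c^\infty(\Omega)$. Expanding the quadratic form, we get
\begin{equation}\label{eq:expand}
E(w)=E(u)+E(v)+2\E(u,w-u)+2\E(v_\lambda,r)+E(r),
\end{equation}
and we estimate the last three terms in turn.

In $\Omega$ the function $Pu$ is smooth and normal to $T_uN$, while $w-u=\chi\Pi'(u)b+O(|b|^2)$. As $|x|^{-2}$ is locally integrable,
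\[
|\E(u,w-u)|\le C\int_{\operatorname{supp}\chi}|b|^2\,dx\le C\lambda^2.
\]

Concerning $E(r)$, we note that in $O$
\begin{align*}
r&=\Pi(p+a+b)-\Pi(p+a)-\Pi(p+b)+\Pi(p)\\
&=\int_0^1\!\!\int_0^1\Pi''(p+sa+tb)[a,b]\,ds\,dt,
\end{align*}
while outside $O$ we use $r=\Pi(u+\chi b)-\Pi(u)-b$. In both regions \eqref{eq:ab} gives
\begin{equation}\label{eq:r}
|x|^k|\nabla^kr|\le C_k\,\nu(|x|),\qquad\nu(\rho):=\min(\rho,\lambda,\lambda/\rho).
\end{equation}
Write $r=\sum_{i\in\Z}r_i$ by means of a dyadic partition of unity, with $r_i$ supported where $|x|\sim2^i$. By \eqref{eq:r} and scale invariance, $E(r_i)^{1/2}\le C\nu(2^i)$. Summing over $i$ yields $E(r)^{1/2}\le C\lambda|\log\lambda|$.

Finally, in $O$ we can also write
\[
r=\Pi(v_\lambda+a)-v_\lambda-a=\Pi'(v_\lambda)a-Ax+O(|x|^2).
\]
Since $Pv_\lambda\perp T_{v_\lambda}N$, this implies
\[
|Pv_\lambda\cdot(r+Ax)|\le C|x|^2|Pv_\lambda|.
\]
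The same bound is trivial outside $O$, because $r$ is bounded. Now $Pv_\lambda=\lambda^{-n}(Pv)(\cdot/\lambda)$, and $|x|^2Pv$ is integrable for $n\ge3$. Hence \eqref{eq:dipole} gives
\[
\E(v_\lambda,r)=-\gamma_n\lambda\tr(A^TB)+O(\lambda^2).
\]

Inserting these estimates into \eqref{eq:expand}, we arrive at
\[
E(w)=E(u)+E(v)-2\gamma_n\lambda\tr(A^TB)+O(\lambda^2\log^2\lambda).
\]
By \eqref{eq:orient} this is less than $E(u)+E(v)$ for small $\lambda$. Since $\|r\|_{L^\infty}\le C\lambda$, Lemma \ref{lem:class}(3) shows that $[w]=[u]+[v]$.
\end{proof}

In case \eqref{I} we shall instead remove a small ball from each of the maps $u$ and $\tilde v$, and join the two boundaries by a cylinder. To this end, we associate to $z=z_1+iz_2\in\mathbb C$ the linear map
\[
M_z:\R^3\to\R^2,\qquad M_zx=(z_1x_1,z_2x_2).
\]
If $|z|=1$, then $M_z$ has $3$-energy $4\pi/3$ on the unit ball. The next lemma shows that the cylinder costs less than the two balls.

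\begin{lemma}\label{lem:neck}
Let $a,b\in[0,\pi/4]$. There are $T\ge0$ and a smooth map $F:[-T,0]\times\Sp^2\to\R^2$ with $F(0,\omega)=M_{e^{ia}}\omega$, $F(-T,\omega)=M_{e^{ib}}\omega$ and
\[
\int_{-T}^0\int_{\Sp^2}\big(|\partial_tF|^2+|\nabla_\omega F|^2\big)^{3/2}\,d\omega\,dt\le\frac{99}{100}\cdot\frac{8\pi}3.
\]
\end{lemma}

\begin{proof}
If $a=b$ we take $T=0$. Otherwise let $\mu=(a+b)/2$ and $\theta=\frac32|a-b|\in(0,3\pi/8]$. The curve
\[
z=\Big(\frac{\cos\theta}{\cos3\tau}\Big)^{1/3}e^{i(\mu+\tau)},\qquad|\tau|\le\theta/3,
\]
joins $e^{ia}$ and $e^{ib}$. It is chosen so that
\[
z^3=e^{3i\mu}\cos\theta\,(1+i\tan3\tau)
\]
runs along a straight segment. We reparametrize it by $t\in[-T,0]$, starting at $e^{ib}$, in such a way that $|\dot z|=|z|$, and we set $F(t,\omega)=M_{z(t)}\omega$. Then
\begin{align*}
|\partial_tF|^2+|\nabla_\omega F|^2&=|M_{\dot z}\omega|^2+|z|^2-|M_z\omega|^2\\
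&=|z|^2\big(1+\kappa(\omega_1^2-\omega_2^2)\big),\qquad\kappa:=\frac{\dot z_1^2-z_1^2}{|z|^2}.
\end{align*}
The derivative of $z^3$ has argument $3\mu\pm\pi/2$, so $\dot z$ has argument $\mu-2\tau\pm\pi/2$. Consequently
\[
\kappa=\sin^2(\mu-2\tau)-\cos^2(\mu+\tau)=-\cos(2\mu-\tau)\cos3\tau,
\]
and in particular $|\kappa|\le\cos3\tau$.

The function $\omega_1^2-\omega_2^2$ has mean zero on $\Sp^2$, and its square has mean $4/15$. Using $(1+y)^{3/2}\le(1+y)(1+y/2)$ for $y\ge-1$, we infer
\[
\int_{\Sp^2}\big(|\partial_tF|^2+|\nabla_\omega F|^2\big)^{3/2}d\omega\le4\pi|z|^3\Big(1+\frac2{15}\cos^23\tau\Big).
\]
Furthermore $|z|^3\,dt=\frac13|d(z^3)|=\cos\theta\,(\cos3\tau)^{-2}\,|d\tau|$. The energy of $F$ is therefore at most
\[
4\pi\cos\theta\int_{-\theta/3}^{\theta/3}\Big(\frac1{\cos^23\tau}+\frac2{15}\Big)d\tau=\frac{8\pi}3\Big(\sin\theta+\frac2{15}\,\theta\cos\theta\Big).
\]
On $[0,3\pi/8]$ the last bracket is increasing, since its derivative is at least $\cos\theta-\frac2{15}\theta>0.38-0.16$. At $\theta=3\pi/8$ it is less than $0.924+\frac2{15}\cdot1.18\cdot0.383<0.99$.
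\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bind} in case \eqref{I}]
Every real $2\times3$ matrix can be written as $R_1M_zR_2$ with $R_1\in SO(2)$, $R_2\in SO(3)$ and $z_1\ge z_2\ge0$. Indeed, in the singular value decomposition a reflection can be moved from $R_1$ to $R_2$, and the sign of $\det R_2$ can then be changed freely, because $M_z$ annihilates the third coordinate.

We apply this to the maps $A$ and $B$ in \eqref{eq:norm}. For $A$ we choose a suitable orthonormal basis of $T_p\Sp^2\cong\R^2$, and rotate and dilate the domain of $u$. For $B$ we compose $\tilde v$ with a rotation about $p$, and rotate and dilate its domain. We may thus assume that
\[
A=M_{e^{ia}},\qquad B=M_{e^{ib}},\qquad a,b\in[0,\pi/4].
\]
Let $T$ and $F$ be given by Lemma \ref{lem:neck}, and let $\exp:\R^2\to\Sp^2$ be the exponential map at $p$, which is $1$-Lipschitz.

Near the origin $u=\exp f$, where $f\in C^1$, $f(0)=0$ and $\nabla f(0)=A$. Let $\eta$ be a smooth function which vanishes on $B_1$ and equals one outside $B_2$. For small $\eps>0$ put
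\[
u_\eps(x):=\exp\big(Ax+\eta(x/\eps)(f(x)-Ax)\big),\qquad|x|\le2\eps,
\]
and $u_\eps=u$ elsewhere. Then $u_\eps(\eps\omega)=\exp(\eps A\omega)$ for $\omega\in\Sp^2$, and $|\nabla u_\eps|=1+o(1)$ as well as $|\nabla u|=1+o(1)$ uniformly on $B_{2\eps}$. Hence
\begin{equation}\label{eq:remove}
\int_{|x|>\eps}|\nabla u_\eps|^3\,dx=E(u)-\frac{4\pi}3\eps^3+o(\eps^3).
\end{equation}
We construct $\tilde v_\eps$ from $\tilde v$ and $B$ in the same way. With $\lambda=\eps^2e^{-T}$ we now define
\[
w(x):=\begin{cases}
u_\eps(x),&|x|\ge\eps,\\
\exp(\eps F(t,\omega)),&x=\eps e^t\omega,\quad-T\le t\le0,\\
\tilde v_\eps(\lambda x/|x|^2),&|x|\le\eps e^{-T}.
\end{cases}
\]
The three expressions agree on the interfaces, so $w\in X$. By conformal invariance, \eqref{eq:remove} and Lemma \ref{lem:neck},
\[
E(w)\le E(u)+E(v)-\frac1{100}\cdot\frac{8\pi}3\,\eps^3+o(\eps^3),
\]
which is less than $E(u)+E(v)$ for small $\eps$.

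It remains to identify the class of $w$. For $|x|\ge\eps e^{-T}$ both $w-u$ and $v_\lambda-p$ are $O(\eps)$, while for $|x|\le\eps e^{-T}$ both $w-v_\lambda$ and $u-p$ are $O(\eps)$. Thus \eqref{eq:close} holds, and $[w]=[u]+[v]$.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:dir}}\label{sec:proof}

We begin with the existence part of Theorem \ref{thm:main}. Every class contains a smooth map, so $m$ is finite, and $m(0)=0$ is attained by constants. By Lemma \ref{lem:reg} and Proposition \ref{prop:bind},
\begin{equation}\label{eq:cond}
m(\beta+\beta')<m(\beta)+m(\beta')\quad\text{if $\beta,\beta'\ne0$ and $m(\beta)$, $m(\beta')$ are attained.}
\end{equation}
Suppose that the set $\mathcal S$ of classes without a minimizer is not empty. With $\eps_0$ as in Lemma \ref{lem:class}, choose $\alpha\in\mathcal S$ such that $m(\alpha)<\inf_{\mathcal S}m+\eps_0$. Then every class $\beta$ with $m(\beta)\le m(\alpha)-\eps_0$ contains a minimizer.

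We apply Proposition \ref{prop:split} to a minimizing sequence for $m(\alpha)$, and denote by $\alpha_1,\dots,\alpha_k$ those of the classes $[v^i]$ which are non-zero. Since $\alpha\ne0$, we have $k\ge1$. If $k=1$, the corresponding map $v^i$ would be a minimizer by \eqref{eq:split}. Thus $k\ge2$ and
\begin{equation}\label{eq:sum}
\alpha=\alpha_1+\dots+\alpha_k,\qquad m(\alpha_1)+\dots+m(\alpha_k)\le m(\alpha).
\end{equation}
Each $m(\alpha_i)$ is at least $\eps_0$. Hence each is at most $m(\alpha)-\eps_0$ and is attained. Put $\beta_i=\alpha_1+\dots+\alpha_i$. We claim that
\[
m(\beta_i)<m(\alpha_1)+\dots+m(\alpha_i),\qquad2\le i\le k.
\]
For $i=2$ this is \eqref{eq:cond}. If it holds for some $i<k$, then $m(\beta_i)\le m(\alpha)-\eps_0$, so $m(\beta_i)$ is attained. It follows that $m(\beta_{i+1})\le m(\beta_i)+m(\alpha_{i+1})$, by \eqref{eq:cond} if $\beta_i\ne0$ and trivially otherwise. This proves the claim. For $i=k$ it contradicts \eqref{eq:sum}, and we conclude that $\mathcal S=\emptyset$.

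Assertion (1) is contained in Lemma \ref{lem:reg}, and Assertion (2) now follows from \eqref{eq:cond}. To prove Assertion (3), apply Proposition \ref{prop:split} to an arbitrary minimizing sequence $u_j$ in a class $\alpha\neq0$. In view of \eqref{eq:bind}, the relations \eqref{eq:sum} force $k=1$. Hence some $v^i$ lies in the class $\alpha$ and has energy $m(\alpha)$. The functions $D(u_j\circ g_{\xi^i_j})$ then converge to $Dv^i$ weakly in $L^q$, with convergence of the norms, and therefore strongly. This completes the proof of Theorem \ref{thm:main}.

We turn to Theorem \ref{thm:dir}. By the assumption on the trace of $u_0$, no admissible map is constant in $\Omega$. Lemma \ref{lem:reg}, Proposition \ref{prop:bind} and Theorem \ref{thm:main} thus give
\begin{equation}\label{eq:dirbind}
m_\Omega(\alpha'+\beta)<m_\Omega(\alpha')+m(\beta)\quad\text{if $\beta\ne0$ and $m_\Omega(\alpha')$ is attained.}
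\end{equation}
Let $\mathcal S$ now be the set of classes for which $m_\Omega$ is finite but not attained. If it is not empty, choose $\alpha\in\mathcal S$ with $m_\Omega(\alpha)<\inf_{\mathcal S}m_\Omega+\eps_0$, and apply Proposition \ref{prop:split} to a minimizing sequence. The map $v^0$ is the limit of this sequence itself, so $v^0=u_0$ outside $\Omega$. Put $\beta=\alpha-[v^0]$. From \eqref{eq:split} and the subadditivity of $m$ we get
\[
m_\Omega(\alpha)\ge E(v^0)+m(\beta)\ge m_\Omega(\alpha-\beta)+m(\beta).
\]
If $\beta=0$, then $v^0$ is a minimizer, which is excluded. If $\beta\ne0$, then $m_\Omega(\alpha-\beta)\le m_\Omega(\alpha)-\eps_0$, so $m_\Omega(\alpha-\beta)$ is attained and we contradict \eqref{eq:dirbind}. Hence $m_\Omega$ is attained whenever it is finite. In particular $m_\Omega([u_0])$ is attained, and \eqref{eq:dirbind} with $\alpha'=[u_0]$ shows that $m_\Omega$ is finite in every class. Together with Lemma \ref{lem:reg}, this proves Theorem \ref{thm:dir}.

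\begin{remark}
For $N=\Sp^n$, the integral formula for the degree and the Gagliardo--Nirenberg inequality give
\[
|\deg u|\le C\int_{\R^n}|(-\Delta)^{n/4}u|^2\,dx.
\]
When $n=2$, the best constant is attained by all non-constant rational maps. Theorem \ref{thm:main} shows that for $n\ge3$ it is attained by no non-constant map, although every degree contains a minimizer. Indeed, \eqref{eq:bind} gives $m(2k)<2m(k)$ for all $k\ne0$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{An} G. Angelsberg, \emph{Large solutions for biharmonic maps in four dimensions}, Calc. Var. Partial Differential Equations \textbf{30} (2007), 417--447.

\bibitem{AS} P. Antonelli and C. Sparber, \emph{Existence of solitary waves in dipolar quantum gases}, Phys. D \textbf{240} (2011), 426--431.

\bibitem{BCD} H. Bahouri, J.-Y. Chemin, and R. Danchin, \emph{Fourier Analysis and Nonlinear Partial Differential Equations}, Springer, 2011.

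\bibitem{BK} M. Bauer and E. Kuwert, \emph{Existence of minimizing Willmore surfaces of prescribed genus}, Int. Math. Res. Not. (2003), 553--576.

\bibitem{Be} W. Beckner, \emph{Sharp Sobolev inequalities on the sphere and the Moser--Trudinger inequality}, Ann. of Math. \textbf{138} (1993), 213--242.

\bibitem{Bo} J.-M. Bony, \emph{Calcul symbolique et propagation des singularit\'es pour les \'equations aux d\'eriv\'ees partielles non lin\'eaires}, Ann. Sci. \'Ecole Norm. Sup. \textbf{14} (1981), 209--246.

\bibitem{BC} H. Brezis and J.-M. Coron, \emph{Large solutions for harmonic maps in two dimensions}, Comm. Math. Phys. \textbf{92} (1983), 203--215.

\bibitem{BL} H. Brezis and E. H. Lieb, \emph{A relation between pointwise convergence of functions and convergence of functionals}, Proc. Amer. Math. Soc. \textbf{88} (1983), 486--490.

\bibitem{BN} H. Brezis and L. Nirenberg, \emph{Degree theory and BMO. I}, Selecta Math. \textbf{1} (1995), 197--263.

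\bibitem{DL} F. Da Lio, \emph{Fractional harmonic maps into manifolds in odd dimension $n>1$}, Calc. Var. Partial Differential Equations \textbf{48} (2013), 421--445.

\bibitem{De} G. H. Derrick, \emph{Comments on nonlinear wave equations as models for elementary particles}, J. Math. Phys. \textbf{5} (1964), 1252--1254.

\bibitem{DK} F. Duzaar and E. Kuwert, \emph{Minimization of conformally invariant energies in homotopy classes}, Calc. Var. Partial Differential Equations \textbf{6} (1998), 285--313.

\bibitem{FN} L. Faddeev and A. J. Niemi, \emph{Stable knot-like structures in classical field theory}, Nature \textbf{387} (1997), 58--61.

\bibitem{Fu} M. Fuchs, \emph{The blow-up of $p$-harmonic maps}, Manuscripta Math. \textbf{81} (1993), 89--94.

\bibitem{GN} A. Gastel and A. J. Nerf, \emph{Minimizing sequences for conformally invariant integrals of higher order}, Calc. Var. Partial Differential Equations \textbf{47} (2013), 499--521.

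\bibitem{GS} A. Gastel and C. Scheven, \emph{Regularity of polyharmonic maps in the critical dimension}, Comm. Anal. Geom. \textbf{17} (2009), 185--226.

\bibitem{GiS} M. Gillard and P. Sutcliffe, \emph{Hopf solitons in the Nicole model}, J. Math. Phys. \textbf{51} (2010), 122305.

\bibitem{HL} R. Hardt and F.-H. Lin, \emph{Mappings minimizing the $L^p$ norm of the gradient}, Comm. Pure Appl. Math. \textbf{40} (1987), 555--588.

\bibitem{Jo} J. Jost, \emph{The Dirichlet problem for harmonic maps from a surface with boundary onto a $2$-sphere with nonconstant boundary values}, J. Differential Geom. \textbf{19} (1984), 393--401.

\bibitem{Li} E. H. Lieb, \emph{On the lowest eigenvalue of the Laplacian for the intersection of two domains}, Invent. Math. \textbf{74} (1983), 441--448.

\bibitem{MSS} N. S. Manton, B. J. Schroers, and M. A. Singer, \emph{The interaction energy of well-separated Skyrme solitons}, Comm. Math. Phys. \textbf{245} (2004), 123--147.

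\bibitem{MS} K. Mazowiecka and A. Schikorra, \emph{Minimal $W^{s,n/s}$-harmonic maps in homotopy classes}, J. Lond. Math. Soc. \textbf{108} (2023), 742--836.

\bibitem{MY} L. Mou and P. Yang, \emph{Regularity for $n$-harmonic maps}, J. Geom. Anal. \textbf{6} (1996), 91--112.

\bibitem{Ni} D. A. Nicole, \emph{Solitons with non-vanishing Hopf index}, J. Phys. G \textbf{4} (1978), 1363--1369.

\bibitem{Ri} T. Rivi\`ere, \emph{Minimizing fibrations and $p$-harmonic maps in homotopy classes from $S^3$ into $S^2$}, Comm. Anal. Geom. \textbf{6} (1998), 427--483.

\bibitem{SU} J. Sacks and K. Uhlenbeck, \emph{The existence of minimal immersions of $2$-spheres}, Ann. of Math. \textbf{113} (1981), 1--24.

\bibitem{Sc} A. Schikorra, \emph{Regularity of $n/2$-harmonic maps into spheres}, J. Differential Equations \textbf{252} (2012), 1862--1911.

\bibitem{St} P. Strzelecki, \emph{Regularity of $p$-harmonic maps from the $p$-dimensional ball into a sphere}, Manuscripta Math. \textbf{82} (1994), 407--415.

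\bibitem{VS} J. Van Schaftingen, \emph{Estimates by gap potentials of free homotopy decompositions of critical Sobolev maps}, Adv. Nonlinear Anal. \textbf{9} (2020), 1214--1250.

\bibitem{WZ} G. Wang and M. Zhang, \emph{The sharp curl-Sobolev inequality}, preprint (2026), arXiv:2607.23827.

\bibitem{We} M. I. Weinstein, \emph{Nonlinear Schr\"odinger equations and sharp interpolation estimates}, Comm. Math. Phys. \textbf{87} (1983), 567--576.

\end{thebibliography}
\end{document}
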